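\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\TET}{\Theta_X}
\newcommand{\OM}{\Omega_X}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\numberwithin{equation}{section}

\title{ON THE NUMBER OF MODULI OF A CANONICALLY POLARIZED MANIFOLD AND ITS MIYAOKA--YAU DEFECT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $X$ be a complex projective manifold of dimension $n\geq 2$ with ample canonical divisor $K_X$ and tangent bundle $\TET$. It is shown that
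$$
h^1(\TET)\leq C_n\,\big(2(n+1)c_2-nc_1^2\big)\cdot K_X^{n-2},
$$
where $C_n$ is explicit and depends only on $n$. No condition is imposed on the Picard group or on the Chern numbers. For surfaces of general type with $c_2\leq\frac38K_X^2$ we obtain the sharp inequality $h^1(\TET)\leq\frac12(3c_2-K_X^2)$. For all surfaces of general type with positive index we obtain $h^1(\TET)\leq 3c_2-K_X^2$.

The proof puts a Higgs field on the universal extension defined by the Kodaira--Spencer classes and counts these classes on a destabilizing quotient.
\end{abstract}

\section{Introduction}

The rigidity theorem of Calabi and Vesentini \cite{CV} says that $H^1(\TET)=0$ when $X$ is a smooth compact quotient of the complex ball of dimension $n\geq2$. By the work of Yau \cite{Y}, these quotients are recognized numerically. For any $X$ with $K_X$ ample the integer
$$
\Delta(X)=\big(2(n+1)c_2(X)-nc_1(X)^2\big)\cdot K_X^{n-2}
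$$
is nonnegative, and it vanishes precisely for ball quotients. We call it the \emph{Miyaoka--Yau defect} of $X$. So a manifold without defect has no moduli. One is led to the quantitative question: \emph{is $h^1(\TET)$ bounded by a multiple of $\Delta(X)$, with a factor depending only on the dimension?}

For minimal surfaces of general type, Catanese \cite{C} bounded the number of moduli by $10\chi(\OO_X)+3K_X^2+108$. This does not detect the defect. The first estimate that does is due to Reider \cite{R}, who proved
\begin{equation}\label{reider}
h^1(\TET)\leq 9\,(3c_2-K_X^2)\quad\mbox{if $n=2$, $K_X$ is ample and $c_2\leq\tfrac38K_X^2$.}
\end{equation}
In higher dimension, Bogomolov and Zhgoon \cite[Corollary 5.3]{BZ} have recently bounded $h^1(\TET)$ by a function of the ratio $c_2K_X^{n-2}/K_X^n$. They require this ratio to be less than $\frac12$, and they require $K_X$ to generate the N\'eron--Severi group modulo torsion. To our knowledge the question has remained open for $n\geq3$. We answer it affirmatively.

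\begin{thm}\label{th1}
Let $X$ be a complex projective manifold of dimension $n\geq2$ with $K_X$ ample. Then
$$
h^1(\TET)\leq n^2m^n\,\Delta(X),
$$
where $m=(2n+2)a+2$ and $a=\frac12(n+2)(n^2+n+4)+1$.
\end{thm}

The order of growth is optimal in every dimension. Indeed, if $Y$ is fixed and $C$ is a curve of genus $g$, then $\Delta(C\times Y)$ is proportional to $g-1$, while $C\times Y$ has at least $3g-3$ moduli.

For surfaces, where $\Delta(X)=2(3c_2-K_X^2)$, the constants are small and ampleness is not needed.

\begin{thm}\label{th2}
Let $X$ be a smooth projective surface of general type, not necessarily minimal.
\begin{enumerate}
\item[(a)] If $c_2\leq\frac38K_X^2$, then $h^1(\TET)\leq\frac12(3c_2-K_X^2)$.
\item[(b)] If $X$ has positive index, i.e.\ $c_2<\frac12K_X^2$, then $h^1(\TET)\leq 3c_2-K_X^2$.
\item[(c)] In all cases $h^1(\TET)\leq5(3c_2-K_X^2)$.
\end{enumerate}
The constant in (a) is optimal: equality is attained for every value of $3c_2-K_X^2$ in $4\mathbb{Z}_{\geq0}$.
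\end{thm}

Behind these estimates is the fact that a small defect confines all Kodaira--Spencer classes to one divisor of small degree.

\begin{thm}\label{th3}
Let $X$ be as in Theorem \ref{th1} and assume $\Delta(X)<K_X^n/n^2$. Then there is an effective divisor $D$, possibly zero, with $D\cdot K_X^{n-1}\leq\Delta(X)$ such that the map $H^1(\TET)\to H^1(\TET(D))$ vanishes. In particular, $X$ is infinitesimally rigid if it contains no prime divisor of canonical degree at most $\Delta(X)$.
\end{thm}

\medskip\noindent
{\bf Outline of the proof.}
Set $V=H^1(\TET)=\mathrm{Ext}^1(\OM,\OO_X)$, where $\OM$ is the cotangent bundle. The identity of $V$ defines the universal extension
\begin{equation}\label{ext}
0\longrightarrow V^{\ast}\otimes\OO_X\longrightarrow\UU\stackrel{\pi}{\longrightarrow}\OM\longrightarrow0.
\end{equation}
The idea of bounding $\dim V$ through the instability of $\UU$ is Reider's \cite{R}, as is the appearance of divisors supporting the classes in $V$. The same extension is used in \cite{BZ}.

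\smallskip\noindent
{\it Step 1.} Simpson \cite{S} derives the Miyaoka--Yau inequality from a Higgs field on $\OM\oplus\OO_X$. We lift that field to $\UU\oplus\OO_X$. When the defect is small, the maximal destabilizing subsheaf has a quotient of rank $\dim V$. This quotient is generically generated by $V^{\ast}$, and its Chern numbers are controlled by $\Delta(X)$.

\smallskip\noindent
{\it Step 2.} On a surface, such a quotient determines a globally generated torsion sheaf. We filter it by structure sheaves of curves and of points, each with a one-dimensional space of sections. Chern numbers then bound the length of the filtration, and hence $\dim V$. The general case is reduced to a pluricanonical surface section.

\smallskip\noindent
{\it Step 3.} For surfaces of small positive index one must go further along the Harder--Narasimhan filtration. To see that the resulting quotient is still generically generated, we vary the polarization and use Bogomolov's theorem on line subsheaves of $\OM$.

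\medskip\noindent
{\bf Concluding remarks.}
Only the constant of Theorem \ref{th2}(a) is shown to be optimal. Our extremal surfaces there are blow-ups of ball quotients, and we do not determine the best constant among minimal surfaces. The best constant in (b) lies between $\frac12$ and $1$. In (c) it is at least $\frac32$, as the product of two curves of genus $2$ shows. The constant in Theorem \ref{th1} comes from effective very ampleness and is presumably far too large.

\medskip\noindent
{\bf Organization of the paper.}
In \S1 we study the Higgs bundle $\UU\oplus\OO_X$ and prove Theorem \ref{th3}. In \S2 we bound the rank of a generically generated sheaf. Theorem \ref{th1} is proved in \S3. The change of polarization is carried out in \S4, and \S5 contains the proof of Theorem \ref{th2}.

\section{The universal extension as a Higgs bundle}

Throughout this section either $K=K_X$ is ample and $n\geq2$, or $X$ is a minimal surface of general type. For a coherent sheaf $\FF$ we write $r(\FF)$ for the rank and set
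$$
d(\FF)=c_1(\FF)\cdot K^{n-1},\qquad w(\FF)=2\,\ch_2(\FF)\cdot K^{n-2}.
$$
These three functions are additive in exact sequences, and the slope of $\FF$ is $d(\FF)/r(\FF)$. We put $h=\dim V$, $k=K^n$ and $w_0=w(\OM)=(c_1^2-2c_2)\cdot K^{n-2}$. Then
\begin{equation}\label{Delta}
\Delta:=\Delta(X)=k-(n+1)w_0.
\end{equation}

We use the following known facts.
\begin{enumerate}
\item[(F1)] (Hodge index theorem.) $Z^2\cdot K^{n-2}\leq(Z\cdot K^{n-1})^2/k$ for every divisor $Z$.
\item[(F2)] $\OM$ is slope semistable with respect to $K$, see \cite{E}, \cite{T}.
\item[(F3)] (Bogomolov inequality, \cite{S}, \cite{La}.) If a torsion free Higgs sheaf $\FF$ is slope semistable with respect to an ample divisor $H$, then
$2\,\ch_2(\FF)\cdot H^{n-2}\leq c_1(\FF)^2\cdot H^{n-2}/r(\FF)$.
Here semistability is tested on subsheaves invariant under the Higgs field, which may be zero.
\item[(F4)] No invertible subsheaf of $\OM$ is big, see \cite{B}.
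\end{enumerate}

On a minimal surface (F3) also holds with $H$ replaced by the nef and big divisor $K$. To see this, let $\FF$ be $K$-semistable and let $H=K+\epsilon A$ with $A$ ample and $\epsilon>0$ rational. Let $\FF_i$ be the Harder--Narasimhan factors of the Higgs sheaf $\FF$ for $H$, and put $\eta_i=c_1(\FF_i)/r(\FF_i)-c_1(\FF)/r(\FF)$. By (F3) and the index theorem,
$$
2\,\ch_2(\FF)-\frac{c_1(\FF)^2}{r(\FF)}\leq\sum_i r(\FF_i)\,\eta_i^2\leq\sum_i r(\FF_i)\frac{(H\cdot\eta_i)^2}{H^2}.
$$
We have $K\cdot\eta_1\leq0$, and the $A$-slopes of subsheaves of $\FF$ are bounded above. Hence $H\cdot\eta_i\leq H\cdot\eta_1\leq c\,\epsilon$ with $c$ independent of $\epsilon$. Since $\sum r(\FF_i)\eta_i=0$, all the numbers $H\cdot\eta_i$ tend to $0$ with $\epsilon$, and the assertion follows.

\begin{lem}\label{basic}
For a subsheaf $\FF\subset\UU$ let $\rho(\FF)$ denote the rank of $\pi(\FF)$.

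1) One has $d(\FF)\leq\rho(\FF)k/n$. Consequently every quotient of $\UU$ has nonnegative degree.

2) Every quotient $\QQ$ of $\UU$ satisfies $\Hom(\QQ,\OO_X)=0$.

3) If $\rho(\FF)=n$, then $V^{\ast}\otimes\OO_X\to\UU/\FF$ is generically surjective.
\end{lem}
\begin{proof}
The kernel of $\FF\to\OM$ lies in a trivial bundle, so its degree is at most $0$. By (F2) the image has degree at most $\rho(\FF)k/n$. As $d(\UU)=k$, this gives 1). In the dual of \eqref{ext} the coboundary map $V\to H^1(\TET)$ is an isomorphism, and $H^0(\TET)=0$ because $X$ is of general type. Thus $H^0(\UU^{\ast})=0$, which gives 2). Part 3) is read from \eqref{ext} at the generic point.
\end{proof}

Define
$$
\EE=\UU\oplus\OO_X,\qquad \theta:\EE\longrightarrow\EE\otimes\OM,\qquad \theta(u,f)=(0,1)\otimes\pi(u).
$$
Since $\theta$ vanishes on the second summand, $\theta\wedge\theta=0$. So $\EE$ is a Higgs bundle with $r(\EE)=h+n+1$, $d(\EE)=k$ and $w(\EE)=w_0$. Let
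$$
0=\EE_0\subset\EE_1\subset\dots\subset\EE_t=\EE
$$
be its Harder--Narasimhan filtration with respect to $K$, by saturated $\theta$-invariant subsheaves. We denote by $r_i,d_i,w_i$ the invariants of $\EE_i/\EE_{i-1}$, and by $\mu_1>\dots>\mu_t$ the slopes.

\begin{lem}\label{HN}
1) For $i\geq1$ one has $\EE_i=\UU_i\oplus\OO_X$, with $\UU_i$ saturated in $\UU$.

2) One has $0\leq\mu_i\leq k/(n+1)$ and $w_i\leq\mu_id_i/k$ for all $i\geq 1$. In particular,
\begin{equation}\label{w0mu}
w_0\leq\frac1k\sum_{i=1}^t\mu_id_i\leq\mu_1.
\end{equation}

3) If $\mu_1>(n-1)k/n^2$, then $\UU_1$ has rank $n$ and $\pi$ is injective on it.
\end{lem}
\begin{proof}
The kernel of $\theta$ is a trivial bundle, while $\mu_1\geq k/r(\EE)>0$. So $\EE_1$ has a local section $(u,f)$ with $\pi(u)\neq0$. Contracting $\theta(u,f)$ with a suitable vector field gives a nonzero local section of $\EE_1\cap(0\oplus\OO_X)$. Since $\EE_1$ is saturated, it contains $0\oplus\OO_X$. This proves 1).

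Put $\rho=\rho(\UU_1)$. Then $r_1\geq\rho+1$ and $d_1\leq\rho k/n$, so that
$$
\mu_1\leq\frac{\rho}{\rho+1}\cdot\frac kn\leq\frac k{n+1}.
$$
If $t\geq2$, the last factor is a quotient of $\UU$, so $\mu_t\geq0$ by Lemma \ref{basic}. From (F3) and (F1) we get $w_i\leq d_i^2/(r_ik)=\mu_id_i/k$. Summing, and using $d_i\geq0$ and $\sum d_i=k$, we obtain \eqref{w0mu}.

For 3), the displayed estimate gives $\mu_1\leq(n-1)k/n^2$ when $\rho\leq n-1$. If $r_1\geq n+2$, then $\mu_1\leq k/(n+2)\leq(n-1)k/n^2$. So the hypothesis forces $\rho=n$ and $r_1=n+1$.
\end{proof}

\begin{pro}\label{small}
Assume $\Delta<k/n^2$. Then $\UU_1$ has rank $n$ and $\pi$ is injective on it. The sheaf $\QQ=\UU/\UU_1$ is torsion free of rank $h$, is generically generated by $V^{\ast}$, and satisfies
$$
0\leq d(\QQ)\leq\Delta,\qquad -w(\QQ)\leq\frac{\Delta}{n+1}.
$$
\end{pro}
\begin{proof}
By \eqref{Delta} the assumption means $w_0>(n-1)k/n^2$. In view of \eqref{w0mu}, Lemma \ref{HN}, 3) applies, and then so does Lemma \ref{basic}, 3). Since $d_1=(n+1)\mu_1\geq(n+1)w_0$, we have $d(\QQ)=k-d_1\leq\Delta$. Since $w_1\leq\mu_1\leq k/(n+1)$, we have $-w(\QQ)=w_1-w_0\leq\Delta/(n+1)$.
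\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $D$ be the divisor of zeros of the determinant of $\pi:\UU_1\to\OM$. Then $D\cdot K^{n-1}=d(\QQ)\leq\Delta$. Where $\UU_1$ is locally free, the adjugate matrix defines a morphism $\OM(-D)\to\UU_1\subset\UU$ lifting the inclusion $\OM(-D)\subset\OM$. This is a morphism of vector bundles $\OM(-D)\to\UU$ defined outside codimension $2$, so it extends to $X$. Hence the pullback of \eqref{ext} to $\OM(-D)$ splits, which says that $V\to H^1(\TET(D))$ is zero.
\end{proof}

\section{Generically generated sheaves on a surface}

In this section $S$ is any smooth connected projective surface.

\begin{lem}\label{filt}
Let $\TT$ be a globally generated coherent sheaf on $S$ whose support has dimension at most $1$. Then there are nonzero effective divisors $D_1,\dots,D_s$, with $s\geq0$, and an integer $\ell\geq0$ such that
$$
c_1(\TT)=\sum_j D_j,\qquad 2\,\ch_2(\TT)=2\ell-\sum_j D_j^2,\qquad h^0(\TT)\leq s+\ell.
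$$
In particular, for every ample divisor $L$ on $S$,
\begin{equation}\label{crude}
h^0(\TT)\leq L\cdot c_1(\TT)+\frac{(L\cdot c_1(\TT))^2}{2L^2}+\ch_2(\TT).
\end{equation}
\end{lem}
\begin{proof}
Suppose $\TT\neq0$. Among its nonzero global sections choose one, $\sigma$, whose annihilator ideal sheaf is maximal. It generates a subsheaf $\OO_Z\subset\TT$.

We claim that $h^0(\OO_Z)=1$. Otherwise the finite dimensional $\mathbb{C}$-algebra $H^0(\OO_Z)$ is not a field, so it contains nonzero elements $f,g$ with $fg=0$. Then $f\sigma$ is a nonzero section with a strictly larger annihilator, a contradiction.

It follows that either $Z$ is a reduced point, or $\OO_Z$ has no nonzero subsheaf with finite support. In the second case $Z$ is a divisor.

The quotient $\TT/\OO_Z$ is again globally generated, so we can repeat the construction. It stops because $\TT$ is noetherian. We obtain a filtration of $\TT$ whose factors are sheaves $\OO_{D_1},\dots,\OO_{D_s}$ and the structure sheaves of $\ell$ points, each factor having $h^0=1$. Since $\ch(\OO_D)=D-\frac12D^2$, the three relations follow.

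Finally, $s\leq L\cdot c_1(\TT)$, and the index theorem gives
$$
\sum D_j^2\leq\sum\frac{(L\cdot D_j)^2}{L^2}\leq\frac{(L\cdot c_1(\TT))^2}{L^2}.
$$
These two estimates yield \eqref{crude}.
\end{proof}

\begin{pro}\label{rank}
Let $\QQ$ be a torsion free sheaf of rank $r$ on $S$, generically generated by its global sections, with $\Hom(\QQ,\OO_S)=0$. Then there are nonzero effective divisors $D_1,\dots,D_s$ and an integer $\ell\geq0$ such that
\begin{equation}\label{data}
c_1(\QQ)=\sum_j D_j,\qquad 2\,\ch_2(\QQ)\leq\sum_j D_j^2-2\ell,\qquad r\leq s+\ell.
\end{equation}
Moreover, for every ample divisor $L$,
\begin{equation}\label{crudeQ}
r\leq L\cdot c_1(\QQ)+\frac{(L\cdot c_1(\QQ))^2}{2L^2}-\ch_2(\QQ).
\end{equation}
\end{pro}
\begin{proof}
Choose $r$ sections which form a basis at the generic point. Dualizing, we get
$$
0\longrightarrow\QQ^{\ast}\longrightarrow\OO_S^{\oplus r}\longrightarrow\TT\longrightarrow0,
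$$
with $\TT$ as in Lemma \ref{filt}. Since $H^0(\QQ^{\ast})=0$, we have $r\leq h^0(\TT)$. The sheaf $\QQ^{\ast}$ is locally free, so $c_1(\TT)=c_1(\QQ)$ and $\ch_2(\TT)=-\ch_2(\QQ^{\ast\ast})\leq-\ch_2(\QQ)$. Now apply the lemma.
\end{proof}

\begin{cor}\label{half}
Let $S=X$ be a minimal surface of general type, and let $\QQ$ be as in Proposition \ref{rank}, with $d(\QQ)<k$. Then
$$
2r(\QQ)\leq d(\QQ)-w(\QQ).
$$
\end{cor}
\begin{proof}
For each $j$ we have $0\leq K\cdot D_j<k$. If $K\cdot D_j=0$, then $D_j^2<0$ by the index theorem. Otherwise $D_j^2\leq(K\cdot D_j)^2/k<K\cdot D_j$. In both cases the even integer $K\cdot D_j-D_j^2$ is at least $2$. By \eqref{data},
$$
2r(\QQ)\leq\sum_j(K\cdot D_j-D_j^2)+2\ell\leq d(\QQ)-w(\QQ).\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{th1}}

By the theorem of Angehrn and Siu \cite{AS}, $bK$ is globally generated for $b=\frac12(n^2+n+4)$. If $B$ is ample and globally generated, then $K+(n+2)B$ is very ample \cite[Example 1.8.23]{L}. Hence $A=aK$ is very ample, and $\OM(2A)$ is globally generated. Put
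$$
H=mK=(2n+2)A+2K.
$$
This divisor is very ample too, since the cited statement allows the addition of a nef divisor. Let $S$ be the intersection of $n-2$ general members of $|H|$. It is a smooth connected surface, and $S=X$ if $n=2$. We apply \S2 with $L=K|_S$, for which $L^2=m^{n-2}k$.

\begin{lem}\label{restr}
The restriction map $V\to H^1(S,\TET|_S)$ is injective.
\end{lem}
\begin{proof}
By the Koszul resolution of the ideal of $S$, it is enough to show $H^i(\TET(-iH))=0$ for $1\leq i\leq n-2$. Put $\FF=\OM(2A)$. The Serre dual of this group is
$$
H^{n-i}\big(\OO_X(K)\otimes\FF\otimes\det\FF\otimes\OO_X((i-1)H+K)\big).
$$
Griffiths' vanishing theorem \cite[\S7.3]{L} says that $\OO_X(K)\otimes\FF\otimes\det\FF\otimes\mathcal{L}$ has no higher cohomology when $\FF$ is globally generated and $\mathcal{L}$ is ample. So the group is zero.
\end{proof}

\noindent
{\it Case 1: $\Delta<k/n^2$.} Let $\QQ$ be the sheaf of Proposition \ref{small}. As $S$ is general, $\QQ|_S$ is torsion free of rank $h$ \cite[Corollary 1.1.14]{HL}. Its Chern classes are the restrictions of those of $\QQ$, and it is generically generated by $V^{\ast}$.

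Suppose there is a nonzero morphism $\QQ|_S\to\OO_S$. Its composition with $V^{\ast}\otimes\OO_S\to\QQ|_S$ is nonzero, so it is given by a nonzero $\xi\in V$. This composition extends to $\UU|_S$, which means that $\xi$ restricts to zero in $H^1(S,\TET|_S)$. That contradicts Lemma \ref{restr}.

So \eqref{crudeQ} applies. Together with Proposition \ref{small} and $d(\QQ)\leq k$, it gives
$$
h\leq m^{n-2}\Big(d(\QQ)+\frac{d(\QQ)^2}{2k}-\frac{w(\QQ)}2\Big)\leq2m^{n-2}\Delta.
$$

\noindent
{\it Case 2: $\Delta\geq k/n^2$.} Choose $n$ global sections of $\OM(2A)$ which are independent at some point of $S$. They define a morphism $\TET\to\OO_X(2A)^{\oplus n}$ and an exact sequence
$$
0\longrightarrow\TET|_S\longrightarrow\OO_S(2A)^{\oplus n}\longrightarrow\TT\longrightarrow0,
$$
where $\TT$ is a globally generated torsion sheaf. The map $V\to H^1(\OO_S(2A))^{\oplus n}$ factors through $H^1(\OO_X(2A))^{\oplus n}$, which is zero by Kodaira vanishing. With Lemma \ref{restr} this gives $h\leq h^0(\TT)$. Furthermore,
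$$
c_1(\TT)=(2na+1)L,\qquad 2\,\ch_2(\TT)=m^{n-2}(4na^2k-w_0).
$$
We have $2na+1\leq m$, $2na^2\leq m^2/4$, $m\leq m^2/8$ and $-w_0\leq\Delta$. Hence \eqref{crude} yields
$$
h\leq m^{n-2}\Big(\big(m+\tfrac12m^2+\tfrac14m^2\big)k+\tfrac12\Delta\Big)\leq m^{n-2}\Big(\tfrac78m^2n^2+\tfrac12\Big)\Delta\leq n^2m^n\Delta.
$$
This completes the proof of Theorem \ref{th1}.

\section{Subsheaves of $\UU$ lying over a foliation}

\begin{lem}\label{fol}
Let $X$ be a minimal surface of general type and let $\FF\subset\UU$ be a subsheaf with $\rho(\FF)=1$. Assume that every nonzero torsion free quotient of $\FF$ has positive degree. Then $w(\FF)\leq0$.
\end{lem}
\begin{proof}
Fix an ample divisor $A$ and put $B=\epsilon A$, with $\epsilon>0$ rational. For a nonzero torsion free sheaf $\RR$ and a $\mathbb{Q}$-divisor $H$ set
$$
\nu_H(\RR)=H\cdot\Big(\frac{c_1(\RR)}{r(\RR)}-B\Big),\qquad w_B(\RR)=w(\RR)-2B\cdot c_1(\RR)+r(\RR)B^2.
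$$
The function $w_B$ is additive. The following is a wall-crossing argument of a familiar kind.

\begin{cl}\label{wall}
Let $\FF'$ be a torsion free sheaf and let $H_0,H_1$ be ample $\mathbb{Q}$-divisors. Suppose $\nu_{H_0}>0$ on all nonzero torsion free quotients of $\FF'$, and $\nu_{H_1}<0$ on all nonzero subsheaves of $\FF'$. Then $w_B(\FF')\leq0$.
\end{cl}

We first deduce the lemma. The $K$-slopes of the nonzero torsion free quotients of $\FF$ are at least $1/r(\FF)$, and their $A$-slopes are bounded below. So for $\epsilon$ small the first hypothesis of the claim holds for $\FF$ with $H_0=K+\epsilon A$.

Let $\OO_X(M)$ be the saturation of $\pi(\FF)$ in $\OM$. By (F4) the divisor $M$ is not big, so $M-B$ is not pseudoeffective. Hence $H_1\cdot(M-B)<0$ for some ample $H_1$. A nonzero subsheaf $\RR\subset\FF$ is an extension of a subsheaf of $\OO_X(M)$, of rank $\rho\in\{0,1\}$, by a subsheaf of a trivial bundle. Therefore
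$$
r(\RR)\,\nu_{H_1}(\RR)\leq\rho\,H_1\cdot(M-B)-(r(\RR)-\rho)\,H_1\cdot B<0.
$$
The claim gives $w_B(\FF)\leq0$, and the lemma follows on letting $\epsilon\to0$.

We now prove the claim by induction on the rank, the case $\FF'=0$ being trivial. Let $\RR$ run through the nonzero torsion free quotients of $\FF'$. The pairs $(\nu_{H_0}(\RR),\nu_{H_1}(\RR))$ have bounded denominators and are bounded below in each coordinate. So each of them dominates one of finitely many minimal pairs. Put $H_x=(1-x)H_0+xH_1$. On $[0,1]$ the function
$$
\varphi(x)=\min_{\RR}\nu_{H_x}(\RR)
$$
is then a minimum of finitely many affine functions with rational coefficients. We have $\varphi(0)>0$ and $\varphi(1)\leq\nu_{H_1}(\FF')<0$. Hence $\varphi(x)=0$ for some rational $x$.

Let $\RR$ be the last Harder--Narasimhan factor of $\FF'$ with respect to $H_x$. It is $H_x$-semistable, and $c_1(\RR)-r(\RR)B$ is orthogonal to $H_x$. By (F3) and the index theorem,
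$$
w_B(\RR)\leq\frac{(c_1(\RR)-r(\RR)B)^2}{r(\RR)}\leq0.
$$
The kernel of $\FF'\to\RR$ satisfies the hypotheses of the claim for the pair $H_x,H_1$. The inductive hypothesis and additivity finish the proof.
\end{proof}

\section{Proof of Theorem \ref{th2}}

A surface of general type has no nonzero vector fields. So blowing up a point increases $h^1(\TET)$ by $2$, while it increases $3c_2-K_X^2$ by $4$. The hypotheses of (a) and (b) are preserved by blowing down. It therefore suffices to prove the three inequalities for minimal surfaces.

The same computation gives the last assertion of the theorem. Smooth compact ball quotients $Y$ exist with $\chi(\OO_Y)$ arbitrarily large. The blow-up of $Y$ in $j\leq\frac3{11}\chi(\OO_Y)$ points satisfies $c_2\leq\frac38K^2$, and it has $h^1(\Theta)=2j$ and $3c_2-K^2=4j$.

From now on $X$ is minimal, and $\chi=\chi(\OO_X)\geq1$. By Noether's formula,
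$$
w_0=3(k-8\chi),\qquad \Delta=k-3w_0=2(3c_2-K^2)=8(9\chi-k).
$$

\subsection{The range $c_2\leq\frac38K^2$}

The assumption reads $w_0\geq k/4$, and we must prove $4h\leq\Delta$. By \eqref{w0mu} we have $\mu_1\geq k/4$.

Suppose first that $\mu_1=k/4$. Then equality holds throughout \eqref{w0mu}, so $d_i=0$ for $i\geq2$. Thus $d_1=k$ and $r_1=4$, and $\rho(\UU_1)=2$ by Lemma \ref{basic}. The quotient $\QQ=\UU/\UU_1$ has $d(\QQ)=0$ and $w(\QQ)=w_0-w_1\geq0$. By Lemma \ref{basic} and Corollary \ref{half} it is zero, so $h=1$. As $\Delta=k/4$ is a positive multiple of $8$, the inequality holds.

Now suppose $\mu_1>k/4$. By Lemma \ref{HN}, 3) we have $r_1=3$ and $\rho(\UU_1)=2$. So $\QQ=\UU/\UU_1$ has rank $h$ and satisfies the hypotheses of Proposition \ref{rank}. Write $D=c_1(\QQ)=\sum_{j=1}^sD_j$ as in \eqref{data}. Then
\begin{equation}\label{quarter}
0\leq K\cdot D_j\leq K\cdot D=k-3\mu_1<k/4.
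\end{equation}
The Bogomolov inequality for $\EE_1$ gives $3w_1\leq(K-D)^2$. Combined with \eqref{data}, it yields
$$
\Delta=k-3w_1-3w(\QQ)\geq\sum_j\big(2K\cdot D_j-3D_j^2\big)-D^2+6\ell.
$$
Since $h\leq s+\ell$, part (a) is a consequence of the following.

\begin{cl}
$\displaystyle\sum_j\big(2K\cdot D_j-3D_j^2\big)-D^2\geq4s$.
\end{cl}
\begin{proof}
By (F1) and \eqref{quarter} we have $D_j^2\leq\frac14K\cdot D_j$ and $D^2\leq\frac14K\cdot D$. Recall that $D_j^2\equiv K\cdot D_j \pmod 2$. Thus $D_j^2\leq-1$ if $K\cdot D_j$ is $1$ or $3$. If $K\cdot D_j=0$, the index theorem gives $D_j^2\leq-2$.

Assume first that no $D_j$ has $K\cdot D_j=2$ and $D_j^2=0$. It is enough to check that
$$
\tfrac74K\cdot D_j-3D_j^2\geq4
$$
for each $j$. If $K\cdot D_j\geq4$, the left side is at least $K\cdot D_j$. If $K\cdot D_j\in\{1,3\}$, it is at least $\frac74+3$. If $K\cdot D_j\in\{0,2\}$, then $D_j^2\leq-2$ and it is at least $6$.

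Assume next that $X$ carries a divisor $E$ with $K\cdot E=2$ and $E^2=0$. Let $Z$ be any divisor with $0\leq K\cdot Z\leq k/4$, and put $e=Z\cdot E$. The class $Z-\frac e2K$ is orthogonal to the nonzero isotropic class $E$, so its square is nonpositive. Since $e$ is an integer,
$$
Z^2\leq e\Big(K\cdot Z-\frac{ek}4\Big)\leq0.
$$
In particular $D^2\leq0$ and $D_j^2\leq0$ for all $j$. It is now enough to check that $2K\cdot D_j-3D_j^2\geq4$. This is clear when $K\cdot D_j\geq2$. For $K\cdot D_j=1$ (resp.\ $0$) the left side is at least $5$ (resp.\ $6$).
\end{proof}

\subsection{Surfaces of positive index}

Here $w_0=3(k-8\chi)\geq3$, and we must prove $2h\leq\Delta$. Let $i$ be the largest index with $\mu_i\geq w_0$. It exists by \eqref{w0mu}. Put $\QQ=\UU/\UU_i$ and
$$
r'=r(\EE_i),\qquad d'=d(\EE_i),\qquad w'=w(\EE_i)=w(\UU_i).
$$
All slopes occurring in $\EE_i$ lie in $[w_0,k/3]$, and all slopes occurring in $\QQ$ lie in $[0,w_0)$. So Lemma \ref{HN}, 2) gives
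\begin{equation}\label{three}
d'\geq r'w_0,\qquad w'\leq\tfrac13d',\qquad w(\QQ)<w_0.
\end{equation}
The last inequality says that $w(\UU_i)>0$.

We claim that $\rho(\UU_i)=2$. Since $d'>0$, we have $\rho(\UU_i)\neq0$. A nonzero torsion free quotient of $\UU_i$, endowed with the zero Higgs field, is a Higgs quotient of $\EE_i$. Its slope is therefore at least $\mu_i>0$. So $\rho(\UU_i)=1$ would contradict Lemma \ref{fol}, and the claim follows.

Consequently $r'\geq3$. By Lemma \ref{basic}, Corollary \ref{half} applies to $\QQ$, whose degree is $k-d'<k$. Using \eqref{three} we find
\begin{align*}
2(h+3)=2r'+2r(\QQ)&\leq2r'+(k-d')-(w_0-w')\\
&\leq k-w_0+2r'-\tfrac23d'\\
&\leq k-w_0+r'\big(2-\tfrac23w_0\big).
\end{align*}
Since $w_0\geq3$ and $r'\geq3$, the last term is at most $6-2w_0$. Hence $2h\leq k-3w_0=\Delta$, which proves (b).

\subsection{The remaining surfaces}

In view of (b) we may assume $k\leq8\chi$. Here an elementary estimate suffices. By Riemann--Roch and Serre duality,
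$$
h=10\chi-2k+h^0(\OM(K)).
$$
We show that $h^0(\OM(K))\leq3k+\chi+1$.

If $\OM(K)$ has a nonzero section, we saturate it to a subsheaf $\OO_X(M)$ with $M$ effective or zero. The quotient embeds in $\OO_X(3K-M)$, so
$$
h^0(\OM(K))\leq h^0(M)+h^0(3K-M).
$$
If both terms are nonzero, their sum is at most $h^0(3K)+1=3k+\chi+1$.

Otherwise only $h^0(M)$ has to be bounded, and we may assume $h^0(M)\geq2$. By (F2) we have $K\cdot M\leq\frac32k$. Let $P$ be the moving part of $|M|$. If $|P|$ maps $X$ onto a surface, then $h^0(M)\leq P^2+2\leq\frac94k+2$ by (F1). If $|P|$ is composed with a pencil, then $P$ is numerically equivalent to at least $h^0(M)-1$ members of the pencil, each of positive canonical degree. So $h^0(M)\leq\frac32k+1$. Both bounds are at most $3k+\chi+1$.

Finally $3c_2-K^2=36\chi-4k\geq4\chi$, and therefore
$$
h\leq11\chi+k+1\leq20\chi\leq5(3c_2-K^2).
$$
This proves (c) and completes the proof of Theorem \ref{th2}.

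\end{document}
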